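\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\dgr}{d_{\mathtt{gr}}}
\newcommand{\Leb}{\mathrm{Leb}}

\title{\textsc{Scaling limits of the graph metric on the range of branching random walks in low dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
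\maketitle

\begin{abstract}
We study the simple random walk on $\bbZ^d$ indexed by a critical Galton--Watson tree with $n$ vertices, and we view its range as a graph. For $d=2,3$ and an offspring distribution with finite variance, we prove that this graph, with distances divided by $n^{1/4}$, converges in the Gromov--Hausdorff--Prokhorov sense. Up to a constant factor, the limit is the support of the integrated super-Brownian excursion, where the distance between two points is the least $\ell^1$-length of a path that joins them inside the support. In particular, any two points of the support are joined by a rectifiable path.

The theorem extends to offspring distributions attracted to a $\gamma$-stable law, in every dimension $d\le \frac{2\gamma}{\gamma-1}-\frac12$. For all $d<\frac{2\gamma}{\gamma-1}$ we also show that the rescaled counting measure of the range converges to Lebesgue measure on the limit set.

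\medskip\noindent
\textbf{Keywords} Branching random walk $\cdot$ Chemical distance $\cdot$ Scaling limit $\cdot$ Brownian snake $\cdot$ ISE $\cdot$ Length metric

\medskip\noindent
\textbf{Mathematics Subject Classification} 60J80 $\cdot$ 60G50 $\cdot$ 60J68 $\cdot$ 60F17
\end{abstract}

\section{Introduction}

Branching random walks (BRWs) indexed by large critical Galton--Watson trees are among the simplest models of random sets with a branching structure. After rescaling they converge to the Brownian snake (S.~Janson and J-F.~Marckert \cite{JM}, C.~Marzouk \cite{Ma}), whose occupation measure in the finite variance case is the integrated super-Brownian excursion (ISE) of D.~Aldous \cite{Al}. These theorems describe the range as a subset of the ambient space. They do not describe it as a graph, because the graph distance depends on the loops that the walk creates at every scale.

The graph structure is understood when loops are absent or small. T.~Duquesne, R.~Khanfir, S.~Lin and N.~Torri \cite{DKLT} consider a BRW with values in a regular tree. They find the size of the range and show that the range, with its graph distance, converges to a Brownian cactus. T.~Duquesne and R.~Khanfir \cite{DK} extend the second result to random trees. On $\bbZ^d$ with $d$ large, G.~Ben Arous, M.~Cabezas and A.~Fribergh \cite{BCF} show that the range is tree-like on large scales.

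In low dimensions the range has macroscopic loops, and the known results concern its size. J-F.~Le Gall and S.~Lin \cite{LL1,LL2} obtain the asymptotics of its cardinality, with critical dimension $4$. See also Q.~Zhu \cite{Zh}, T.~Bai and Y.~Hu \cite{BH} for the capacity, and A.~Aurillard \cite{Au} for stable trees. For $d=2,3$ the limit set has a fractal boundary of dimension larger than $d-1$, by results of L.~Mytnik and E.~Perkins \cite{MP} and of J.~Hong, L.~Mytnik and E.~Perkins \cite{HMP}. Here we obtain the scaling limit of the range as a metric space in these dimensions. To our knowledge, the order of magnitude of its graph distances had not been determined before.

We now state the results. Fix $\gamma\in(1,2]$ and a probability measure $\mu$ on $\bbN=\{0,1,\dots\}$ such that
\[
(\mathbf H)\quad
\begin{cases}
\ \mu \text{ has mean } 1,\ \mu(1)<1 \text{ and } \mu \text{ is aperiodic;}\\
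\ \text{if }\gamma=2,\ \mu\text{ has finite variance;}\\
\ \text{if }\gamma<2,\ \mu\text{ is in the domain of attraction of a $\gamma$-stable law.}
\end{cases}
\]
Let $\xi_1,\xi_2,\dots$ be i.i.d.~with law $\mu$. There is a regularly varying sequence $(a_n)$ of index $1-1/\gamma$ such that $\frac{a_n}{n}(\xi_1+\dots+\xi_n-n)$ converges to the spectrally positive stable law with Laplace exponent $\lambda^\gamma$. When $\gamma=2$, one can take $a_n$ proportional to $\sqrt n$. We set
\[
D=\frac{2\gamma}{\gamma-1}\in[4,\infty),
\]
and \emph{we assume throughout that $(\mathbf H)$ holds and that $2\le d<D$}.

Let $\tau$ be a Galton--Watson tree with offspring distribution $\mu$ and root $\varnothing$. Let $(Y_v)_{v\in\tau}$ be the simple random walk on $\bbZ^d$ indexed by $\tau$, with $Y_\varnothing=0$. We write $\bP_n=\bP(\,\cdot\mid\#\tau=n)$. Under $\bP_n$, the \emph{range} $\cR_n$ is the graph with vertices $Y_v$ and edges $\{Y_{\overleftarrow v},Y_v\}$, where $\overleftarrow v$ is the parent of $v$. Its graph distance is denoted by $\dgr$.

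Let $v(0),\dots,v(2n-2)$ be the contour exploration of $\tau$, extended by $\varnothing$ afterwards, and let $|v|$ be the generation of $v$. By \cite[Theorem 3.1]{Du} and \cite[Theorem 1]{Ma}, under $\bP_n$ and for the uniform topology,
\begin{equation}\label{snake}
\Big(\tfrac1{a_n}\big|v(\lfloor 2ns\rfloor)\big|,\ \tfrac1{\sqrt{a_n}}Y_{v(\lfloor 2ns\rfloor)}\Big)_{s\in[0,1]}
\xrightarrow[n\to\infty]{\text{(law)}}(H_s,W_s)_{s\in[0,1]} .
\end{equation}
Here $H$ is the normalised excursion of the $\gamma$-stable height process. It codes the stable tree through $d_H(s,t)=H_s+H_t-2\min_{[s\wedge t,s\vee t]}H$. Given $H$, the process $W$ is a continuous centred Gaussian process in $\bbR^d$ with i.i.d.~coordinates, $W_0=0$ and $\bE[\|W_s-W_t\|^2\mid H]=d_H(s,t)$. (The result of \cite{Ma} is stated for $d=1$. It gives tightness of each coordinate, and the central limit theorem, applied given the tree, identifies the joint limit.)

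Let $K=W([0,1])$ and let $\mu_W$ be the image of Lebesgue measure on $[0,1]$ under $W$. When $\gamma=2$, $\mu_W$ is a dilation of ISE and $K$ is its support. Our first result concerns the size of the range.

\begin{theorem}\label{main1}
Let $2\le d<D$. Then $\Leb(K)>0$ a.s., and jointly with \eqref{snake},
\[
a_n^{-d/2}\sum_{x\in\cR_n}\delta_{x/\sqrt{a_n}}\xrightarrow[n\to\infty]{\text{(law)}}\Leb(\,\cdot\cap K)
\]
for the weak topology on finite measures. In particular $a_n^{-d/2}\#\cR_n\to\Leb(K)$ in law.
\end{theorem}

For $\gamma=2$, the convergence of $\#\cR_n$ is due to Le Gall and Lin \cite{LL1}, who use local times. The proof given here is different and needs no second moment.

To describe the metric limit, set for $x,y\in K$
\[
d_K(x,y)=\inf\Big\{\int_0^1\|\zeta'(t)\|_1\,dt\ :\ \zeta:[0,1]\to K\text{ Lipschitz},\ \zeta(0)=x,\ \zeta(1)=y\Big\},
\]
with $\inf\emptyset=\infty$. It is not clear a priori that $d_K$ is finite, since the obvious paths in $K$ are Brownian. We use the condition
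\[
(\mathbf C)\qquad 4D(D-d)>2d-3 .
\]
It holds whenever $d\le D-\frac12$. In particular \emph{it holds for $d=2$ and $d=3$, for every $\gamma\in(1,2]$}. The following is our main result.

\begin{theorem}\label{main2}
Assume $(\mathbf C)$.

\smallskip\noindent
$(i)$ Almost surely, $d_K$ is finite and continuous on $K\times K$, and $(K,d_K)$ is a compact geodesic space of Hausdorff dimension $d$. For every $\beta<1/2$ there is an a.s.~finite $C_\beta$ such that $d_K(W_s,W_t)\le C_\beta\, d_H(s,t)^\beta$ for all $s,t$.

\smallskip\noindent
$(ii)$ Jointly with \eqref{snake}, for the uniform topology on $[0,1]^2$,
\begin{equation}\label{cvdist}
\Delta_n(s,t):=\tfrac1{\sqrt{a_n}}\,\dgr\big(Y_{v(\lfloor 2ns\rfloor)},Y_{v(\lfloor 2nt\rfloor)}\big)
\xrightarrow[n\to\infty]{\text{(law)}} d_K(W_s,W_t).
\end{equation}
Let $\mathbf m_{\mathtt{occ}}=\sum_{v\in\tau}\delta_{Y_v}$ and $\mathbf m_{\mathtt{count}}=\sum_{x\in\cR_n}\delta_x$. Jointly with \eqref{cvdist}, for the pointed Gromov--Hausdorff--Prokhorov topology,
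\begin{align*}
\big(\cR_n,\tfrac1{\sqrt{a_n}}\dgr,0,\tfrac1n\mathbf m_{\mathtt{occ}}\big)&\xrightarrow[n\to\infty]{\text{(law)}}(K,d_K,0,\mu_W),\\
\big(\cR_n,\tfrac1{\sqrt{a_n}}\dgr,0,a_n^{-d/2}\mathbf m_{\mathtt{count}}\big)&\xrightarrow[n\to\infty]{\text{(law)}}(K,d_K,0,\Leb).
\end{align*}
The same holds if $\cR_n$ is replaced by the subgraph of $\bbZ^d$ induced by its vertices.
\end{theorem}

For $d=1$ the range is an interval. So for finite variance, Theorem \ref{main2} settles every dimension below the critical one. For $\gamma<2$, condition $(\mathbf C)$ leaves out at most one integer $d<D$. We do not treat that dimension, nor the dimensions $d\ge D$.

The proof has two parts. The first shows that a path of length $h$ in the tree has its endpoints at graph distance $O(\sqrt h)$ (Proposition \ref{moments}). The subtrees attached to the path fill whole boxes, which provide straight shortcuts. We need the part of the path that is left uncovered to be small enough. Its size is governed by the positive root $\alpha$ of $\alpha(\alpha+d-2)=D(D-d)$, and $(\mathbf C)$ says that $\alpha>1/2$. For $\gamma=2$ this exponent goes back to the work of R.~Abraham and W.~Werner \cite{AW} on avoiding probabilities; see also \cite{MP} and J-F.~Le Gall \cite{LG}.

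The second part identifies the limit. As in \cite{DKLT}, we work with pseudo-metrics on $[0,1]$. Every limit point is at least $d_K$. The difficulty is that a path of $K$ could gain length by running through the fractal boundary, where the discrete range cannot follow it. We exclude this in three steps.
\begin{itemize}
\item Two parts of the range that touch must overlap.
\item A rectifiable path of $K$ spends zero time outside the filled region.
\item This null set of times contributes nothing to the limiting distance.
\end{itemize}
The first step uses mean porosity in the sense of P.~Koskela and S.~Rohde \cite{KR}. The third is inspired by the removability arguments of P.~Jones and S.~Smirnov \cite{JS}.

\subsection*{Organization of the paper}
Section \ref{secdef} contains notation and the results on Galton--Watson trees that we use. In Section \ref{seccov} we estimate the probability of covering a box, and we deduce the bound on distances along a path of the tree. In Section \ref{secgeo} we turn these estimates into statements that hold at all vertices of the conditioned tree, and we prove Theorem \ref{main1}. Theorem \ref{main2} is proved in Section \ref{seclim}.

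\section{Notation and preliminary results.}\label{secdef}

\subsection{Definitions.}
The letters $c,C$ denote positive constants that may change from line to line. They depend on $\mu$, on $d$ and on the parameters that are fixed in each statement. The Euclidean norm is $\|\cdot\|$, and $B(x,r)=\{y\in\bbR^d:\|y-x\|_\infty\le r\}$. Distances to sets are taken for $\|\cdot\|_\infty$. A part of a BRW \emph{covers} a box if it crosses every lattice edge that has both ends in the box.

We write $d_\tau$ for the distance in $\tau$, $\Gamma$ for the height of $\tau$, and $Z_g$ for the size of generation $g$. The subtree formed by $u$ and its descendants is $\theta_u$, and its height is $\Gamma(\theta_u)$.

\paragraph{Blocks and nodes.}
Let $h\ge1$ be an integer and let $|u|\in h\bbN$. The \emph{$h$-block} of $u$ consists of the first $h$ generations of $\theta_u$, with their steps. We call $u$ an \emph{$h$-node} if $\Gamma(\theta_u)\ge h$. We often reveal the $h$-blocks one at a time in breadth-first order. The position $Y_u$ is then known before the block of $u$ is revealed, and this block is an independent copy of the block of the root.

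\paragraph{Backbones.}
A \emph{side tree} at $x\in\bbZ^d$ is a step from $x$ to a uniform neighbour, followed by an independent unconditioned BRW. A \emph{backbone of length $h$} is a simple random walk $(S_i)_{0\le i\le h}$ together with $\hat\xi_i-1$ side trees at $S_i$ for each $0<i<h$. Here $\bP(\hat\xi_i=k)=k\mu(k)$, and all these choices are independent. Up to translation, the law of a backbone is invariant under time reversal. Its restrictions to time intervals with disjoint interiors are independent backbones.

We denote by $X(h)$ the distance from $S_0$ to $S_h$ in the graph of the edges crossed by the backbone, side trees included. Thus $X(h)\le h$.

If $w$ is an ancestor of $u$ in $\tau$, we write $[w,u]$ for the path from $w$ to $u$ together with the subtrees attached to its interior vertices.

\subsection{Results on Galton--Watson trees.}
Let $f$ be the generating function of $\mu$. Set $\psi(s)=f(1-s)-1+s$, $q(h)=\bP(\Gamma\ge h)$ and $p_n=\bP(\#\tau=n)$. Under $(\mathbf H)$, the convex function $\psi$ is regularly varying at $0$ with index $\gamma$. We use three known facts.

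\smallskip\noindent
\textbf{(F1)} (R.~Slack \cite{Sl}.) The function $q$ is regularly varying with index $-1/(\gamma-1)=-(D-2)/2$, and $h\psi(q(h))/q(h)\to1/(\gamma-1)$. Given $Z_h>0$, the variable $q(h)Z_h$ converges in law to a variable with Laplace transform $1-\lambda(1+\lambda^{\gamma-1})^{-1/(\gamma-1)}$.

\smallskip\noindent
\textbf{(F2)} (Otter--Dwass formula and local limit theorem.) $p_n\sim c\,a_n/n^2$.

\smallskip\noindent
\textbf{(F3)} (I.~Kortchemski \cite[Theorem 2]{Ko}.) $\bP_n(\Gamma\ge xa_n)\le Ce^{-cx}$ for all $x\ge0$ and all $n$ with $p_n>0$.

\smallskip
The limit law in (F1) has unbounded support and mean $1$. Since $\bE[q(h)Z_h\mid Z_h>0]=1$, the conditional laws in (F1) are uniformly integrable. By regular variation and convexity we also have, locally uniformly in $z\ge0$,
\begin{equation}\label{psi}
\frac{h}{q(h)}\,\psi(q(h)z)\longrightarrow\frac{D-2}{2}\,z^\gamma,
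\qquad
h\,\psi'(q(h)z)\longrightarrow\frac D2\,z^{\gamma-1}.
\end{equation}

The next lemma shows that conditioning on the size has a polynomial cost.

\begin{lemma}\label{transfer}
For all large $n$, all integers $1\le h\le a_n$ and all $j\ge1$,
\begin{equation}\label{smooth}
\bP(\#\tau=j,\ \Gamma\ge h)\le C(a_n/h)^D\,p_n .
\end{equation}
Moreover, for every $g$ and every event $\cA$ concerning a backbone of length $g$,
\begin{equation}\label{mto}
\bE_n\big[\#\{u:|u|=g,\ \Gamma(\theta_u)\ge h,\ [\varnothing,u]\in\cA\}\big]\le C(a_n/h)^D\,\bP(\cA).
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge n$, (F2) gives $p_j\le Cp_n$. For $j\le n$, (F3) bounds the left side of \eqref{smooth} by $Cp_j(a_j/h)^D$. The sequence $p_ja_j^D$ is regularly varying with index $1-1/\gamma>0$, so $p_ja_j^D\le Cp_na_n^D$. This proves \eqref{smooth}.

We now apply the many-to-one formula to the sum over $|u|=g$. The ancestors of $u$ get size-biased offspring, so that $[\varnothing,u]$ becomes a backbone, and $\theta_u$ becomes an independent copy of $\tau$. Given the rest of the tree, the event $\{\#\tau=n\}$ prescribes the size of $\theta_u$. Hence \eqref{mto} follows from \eqref{smooth} after division by $p_n$.
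\end{proof}

\section{Covering estimates and distances along a backbone.}\label{seccov}

\subsection{Covering a box.}
About $1/q(r^2)$ particles are needed for one of them to have descendants at distance $r$. We show that a large multiple of this number covers a whole box of radius $r$, with no logarithmic loss.

\begin{lemma}\label{fill}
There is an integer $L\ge2$ such that the following holds for every large power $r$ of $L$ and every $k\ge1$. Consider at least $k/q(r^2)$ independent BRWs started from points of $B(0,r)$. With probability at least $1-Ce^{-ck}$, their first $2r^2$ generations cover $B(0,r)$.
\end{lemma}

\begin{proof}
\emph{Step 1: one change of scale.} Let $L$ be even and let $r$ be a multiple of $L$. Set $r'=r/L$, $h=r^2$ and $h'=r'^2$. For $y\in B(0,2r)$, let $N_y$ be the number of $u\in\tau$ such that
\[
|u|\in h'\bbN\cap[h/2,h)\quad\text{and}\quad Y_u\in B(y,r').
\]
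There are $L^2/2$ such generations, each of mean size $1$. By the central limit theorem, $\bE[N_y]\ge cL^{2-d}$ for all $y$ once $r$ is large, where $c$ depends only on $d$. Now $q(h')/q(h)\to L^{D-2}$ and $D>d$. We can therefore fix $L$ so that $\bE[q(h')N_y]\ge5q(h)$ for all large $r$.

The variable $N_y$ is at most a sum of $L^2/2$ variables $Z_g$ with $g\in[h/2,h)$. By uniform integrability there are $M<\infty$ and a power $r_*$ of $L$ such that
\begin{equation}\label{onestep}
\bE\big[\min(q(h')N_y,M)\big]\ge4q(h)\qquad\text{for } r\ge r_*,\ y\in B(0,2r).
\end{equation}
The population can double at each generation. So, enlarging $r_*$, we may also assume that an $r_*^2$-block started at $0$ covers $B(0,2r_*)$ with positive probability.

\smallskip
\emph{Step 2: iteration.} Let $r=L^{\bar s}r_*$. For $0\le s\le\bar s$ set $\rho_s=r/L^s$ and $t_s=\sum_{i<s}\rho_i^2$. Let $G_0=\{0\}$, and $G_s=\rho_s\bbZ^d\cap B(0,r)$ for $s\ge1$. Say that $y\in G_s$ is \emph{$s$-rich} if at least $2^sk/q(\rho_s^2)$ vertices $u$ satisfy
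\[
|u|\in\rho_s^2\bbN,\qquad |u|\le t_s,\qquad Y_u\in B(y,\rho_s).
\]
By assumption, $0$ is $0$-rich.

Let $s<\bar s$ and $y'\in G_{s+1}$, and choose $y\in G_s$ with $\|y-y'\|_\infty\le\rho_s$. Reveal the $\rho_s^2$-blocks in breadth-first order. Consider the blocks of the first $\lceil2^sk/q(\rho_s^2)\rceil$ vertices counted above, adding independent blocks if there are too few. To each of them we apply \eqref{onestep} with target $y'-Y_u$. This gives variables in $[0,M]$ whose conditional means are at least $4q(\rho_s^2)$. By Chernoff's bound, their sum is at least $2^{s+1}k$ except with probability $e^{-c2^sk}$. Different blocks contribute different vertices, all of generation at most $t_{s+1}$. Hence
\[
\bP\big(y\text{ is $s$-rich and }y'\text{ is not $(s+1)$-rich}\big)\le e^{-c2^sk}.
\]
In the same way, the probability that $y\in G_{\bar s}$ is $\bar s$-rich and that no corresponding block covers $B(y,r_*)$ is at most $e^{-c2^{\bar s}k}$. The boxes $B(y,r_*)$, $y\in G_{\bar s}$, contain all edges of $B(0,r)$, and $\sum_s\rho_s^2<2r^2$. The probability of failure is thus at most $\sum_{s\ge0}(2L^{s+1}+1)^de^{-c2^sk}\le Ce^{-ck}$.
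\end{proof}

\begin{lemma}\label{single}
For every $A\ge1$ there is $c>0$ such that, for all large integers $r$,
\[
\bP\big(\text{the $r^2$-block of the root covers }B(0,Ar)\ \big|\ \Gamma\ge r^2\big)\ge c.
\]
\end{lemma}

\begin{proof}
We first claim that for all $A',k\ge1$ there is $c>0$ such that, for large $g$ and $\|y\|_\infty\le A'\sqrt g$,
\begin{equation}\label{bunch}
\bP\big(\#\{u:|u|=g,\ Y_u\in B(y,\sqrt g/A')\}\ge k/q(g)\big)\ge c\,q(g).
\end{equation}
Given the tree, each vertex of generation $g$ lies in this box with probability at least some $c'>0$. So with conditional probability at least $c'/2$, a proportion at least $c'/2$ of them do. By (F1), $\bP(Z_g\ge 2k/(c'q(g)))\ge c''q(g)$. This proves \eqref{bunch}.

Let $g=\lfloor r^2/4\rfloor$ and let $\rho$ be the power of $L$ in $(r/(2L),r/2]$. The edges of $B(0,Ar)$ are contained in boxes $B(y_i,\rho)$, $1\le i\le N$, where $y_i\in\bbZ^d$ and $N$ does not depend on $r$. By \eqref{bunch}, with probability at least $cq(g)$, generation $g$ contains $N+1$ disjoint groups of $\lceil1/q(g)\rceil$ vertices located in $B(0,r)$. These groups evolve independently.

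Fix $k$ so that the bound of Lemma \ref{fill} is at least $1/2$. For $i\le N$, \eqref{bunch} shows that with probability at least $c$, the $i$-th group has at least $k/q(\rho^2)$ descendants of generation $2g$ in $B(y_i,\rho)$. With probability at least $1/2$ these cover $B(y_i,\rho)$ by generation $2g+2\rho^2\le r^2$. The last group survives until generation $r^2$ with probability at least $c$. Since $q(g)\ge q(r^2)$, the lemma follows.
\end{proof}

\subsection{Covering the endpoint of a backbone.}

\begin{lemma}\label{exponent}
Let $\alpha>0$ satisfy $\alpha(\alpha+d-2)<D(D-d)$. There is $C$ such that, for every $\Lambda>0$ and every integer $r$ large enough in terms of $\Lambda$, a backbone of length at least $\Lambda r^2$ fails to cover $B(S_0,r)$ with probability at most $C\Lambda^{-\alpha/2}$.
\end{lemma}

\begin{proof}
Take $S_0=0$ and write $q=q(r^2)$. Let $u(x)$ be the probability that a BRW started at $x$ covers $B(0,r)$, and let $P$ be the transition operator of simple random walk. By Lemma \ref{single}, $u(x)\ge c_0q$ for $\|x\|\le r$. A tree covers the box as soon as the subtree of one child of the root does. Therefore
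\[
u\ge F(Pu),\qquad\text{where } F(s)=1-f(1-s)=s-\psi(s).
\]
The function $F$ is nondecreasing and $1$-Lipschitz on $[0,1]$.

\smallskip
\emph{Step 1: a lower bound on $u$.} Choose $\alpha_1>\alpha$ and $g_\infty>0$ such that
\[
\alpha_1(\alpha_1+d-2)/D<d\,g_\infty^{\gamma-1}<D-d .
\]
Set $g_0=\min(c_0,g_\infty)/2$ and, for $\eta>0$,
\[
\phi(x)=g(x)\|x\|^{2-D},\qquad g(x)=g_\infty-(g_\infty-g_0)\|x\|^{-\eta}.
\]
On $\{\|x\|\ge1\}$ we have $g_0\le g\le g_\infty$. Since $(D-2)\gamma=D$, we have there, uniformly,
\[
\nabla^2\phi=\|x\|^{-D}\big((D-2)(D-d)g+O(\eta)\big),\qquad \phi^\gamma=\|x\|^{-D}g^\gamma ,
\]
where $\nabla^2$ is the Laplacian. Fix $\eta$ so small that $\frac1{2d}\nabla^2\phi>\frac{D-2}2\phi^\gamma$ on $\{\|x\|\ge1\}$.

Let $\varepsilon>0$ and $w(x)=q\,(\phi(x/r)-\varepsilon)$. The set $\{\|x\|\ge1,\ \phi\ge\varepsilon\}$ is compact. By Taylor's formula and \eqref{psi}, for large $r$,
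\[
w(x)<F(Pw(x))\qquad\text{whenever }\|x\|>r\text{ and }w(x)>0 .
\]
For large $r$ we also have $w\le c_0q\le u$ on $\{r-1<\|x\|\le r\}$. Suppose that the supremum $M$ of $w-u$ over the lattice points with $\|x\|>r-1$ is positive. It is then attained at a point $x$ with $\|x\|>r$ and $w(x)>0$, and
\[
w(x)<F(Pw(x))\le F(Pu(x))+M\le u(x)+M ,
\]
a contradiction. Hence $u\ge w$ on $\{\|x\|>r-1\}$.

Choose $R_0>1$ such that $d\,g(x)^{\gamma-1}>\alpha_1(\alpha_1+d-2)/D$ for $\|x\|\ge R_0$, and set
\[
V(x)=\frac{\alpha_1(\alpha_1+d-2)}{2d\|x\|^2}\,\mathbf 1_{\{\|x\|>R_0\}} .
\]
Since $\varepsilon$ is arbitrary, \eqref{psi} shows that for every $R$ and all large $r$,
\begin{equation}\label{pot}
r^2\psi'(Pu(x))\ge V(x/r)\qquad\text{for }\|x\|\le Rr .
\end{equation}

\emph{Step 2: a Feynman--Kac bound.} Given $S$, the probability that no side tree at $S_i$ covers the box is $f'(1-Pu(S_i))=1-\psi'(Pu(S_i))$. Let $\mathsf B$ be a Brownian motion with generator $\frac1{2d}\nabla^2$ started at $0$. By \eqref{pot} and Donsker's theorem, the upper limit as $r\to\infty$ of the probability of failure is at most
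\begin{equation}\label{FK}
\bE\Big[\exp\Big(-\int_0^\Lambda V(\mathsf B_t)\,dt\Big)\Big].
\end{equation}
Put $\alpha_2=\alpha_1+d-2$. Define $G=1$ on $\{\|x\|\le R_0\}$, and elsewhere
\[
G(x)=\frac{\alpha_2z^{\alpha_1}+\alpha_1z^{-\alpha_2}}{\alpha_1+\alpha_2},\qquad z=\|x\|/R_0 .
\]
The function $G$ is $C^1$, piecewise $C^2$, and solves $\frac1{2d}\nabla^2G=VG$. If $T_R$ is the hitting time of $\{\|x\|=R\}$, optional stopping gives $\bE[\exp(-\int_0^{T_R}V(\mathsf B_t)dt)]\le CR^{-\alpha_1}$. Thus \eqref{FK} is at most
\[
CR^{-\alpha_1}+\bP(T_R>\Lambda)\le CR^{-\alpha_1}+Ce^{-c\Lambda/R^2}.
\]
Taking $R=\Lambda^{\alpha/(2\alpha_1)}$ gives the result.
\end{proof}

\subsection{The distance between the ends of a backbone.}

\begin{proposition}\label{moments}
Assume $(\mathbf C)$. For every $p\ge1$, $\ \sup_{h\ge1}\bE\big[(X(h)/\sqrt h)^p\big]<\infty$.
\end{proposition}

\begin{proof}
Fix $\bar h$ and set $M_p=\max_{h\le\bar h}\bE[(X(h)/\sqrt h)^p]$. This is finite, and at least $1$ since $X(1)=1$. We bound it independently of $\bar h$.

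\smallskip
\emph{Step 1: higher moments are controlled by the first one.} Let $p\ge3$ be an integer. Write $h\ge2$ as $h_1+h_2$ with $h_1,h_2\le2h/3$. Then $X(h)$ is at most the sum of independent copies of $X(h_1)$ and $X(h_2)$, and $h_1^{p/2}+h_2^{p/2}\le\sqrt{2/3}\,h^{p/2}$. For $1\le k<p$, H\"older's inequality gives $M_k\le M_1^{(p-k)/(p-1)}M_p^{(k-1)/(p-1)}$. Expanding the $p$-th power, we get
\[
M_p\le\max\Big(1,\ \sqrt{2/3}\,M_p+2^pM_1^{\frac p{p-1}}M_p^{\frac{p-2}{p-1}}\Big).
\]
It follows that
\begin{equation}\label{revH}
M_p^{1/p}\le C_pM_1 ,
\end{equation}
where $C_p$ depends only on $p$.

\smallskip
\emph{Step 2: the first moment.} By $(\mathbf C)$, Lemma \ref{exponent} applies with some $\alpha\in(1/2,1)$. Fix an integer $p\ge3$ with $\alpha(1-1/p)>1/2$. Let $N$ be a large integer and let $h$ be large in terms of $N$. Set
\[
s_i=\lfloor ih/N\rfloor,\qquad t=\log N,\qquad r=\big\lceil t\sqrt{h/N}\,\big\rceil .
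\]
Call $i\in\{1,\dots,N\}$ \emph{bad} unless $S_{s_{i-1}}\in B(S_{s_i},r)$ and the backbone covers $B(S_{s_i},r)$. If $i$ is not bad, the distance from $S_{s_{i-1}}$ to $S_{s_i}$ is at most $dr$. In every case it is at most the variable $X_i$ associated with the backbone on $[s_{i-1},s_i]$.

Seen from $S_{s_i}$, the parts before and after time $s_i$ are independent backbones. Their lengths are at least $ir^2/(2t^2)$ and $(N-i)r^2/(2t^2)$. Hoeffding's inequality and Lemma \ref{exponent} give, for $i<N$,
\[
\bP(i\text{ is bad})\le2de^{-t^2/4}+Ct^{2\alpha}\big(i(N-i)\big)^{-\alpha/2}.
\]
Since $\alpha<1$, it follows that $\frac1N\sum_{i\le N}\bP(i\text{ is bad})\le Ct^{2\alpha}N^{-\alpha}$. For $h\le\bar h$, H\"older's inequality and \eqref{revH} yield
\[
\bE[X(h)]\le Ndr+\sum_{i\le N}\bE[X_i;\ i\text{ is bad}]
\le Ndr+C\sqrt N\,\big(t^{2\alpha}N^{-\alpha}\big)^{1-1/p}M_1\sqrt h ,
\]
where $C$ does not depend on $N$. Fix $N$ so that the coefficient of $M_1\sqrt h$ is at most $1/2$. The last bound holds for all $h$ larger than a constant $h_0$, and $X(h)\le h$ otherwise. Hence $M_1\le\max(\sqrt{h_0},\,C+M_1/2)$. So $M_1$ is bounded independently of $\bar h$, and \eqref{revH} completes the proof.
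\end{proof}

\section{Geometry of the range of the conditioned BRW.}\label{secgeo}

\subsection{Estimates at all vertices.}
Let $m=m(n)$ satisfy $4^m\le a_n<4^{m+1}$. For $0\le j\le m$ set
\[
r_j=2^{m-j},\qquad h_j=r_j^2,\qquad\text{so that}\quad 2^{-j-1}<r_j/\sqrt{a_n}\le2^{-j}.
\]
For $v\in\tau$, let $v_j$ be the ancestor of $v$ at generation $h_j\,(\lfloor|v|/h_j\rfloor-1)_+$. We always have $|v|-|v_j|<2h_j$. If $|v|\ge h_j$, then $|v|-|v_j|\ge h_j$ and $v_j$ is an $h_j$-node.

Suppose that for each $g\in h_k\bbN$ we are given an event $\cA_g$ on backbones of length $g$, with $\bP(\cA_g)\le\pi$. We sum \eqref{mto} over $g\le4^ka_n$, and we use (F3) for the larger generations. This gives
\begin{equation}\label{union}
\bP_n\big([\varnothing,u]\in\cA_{|u|}\text{ for some $h_k$-node }u\big)\le C4^{(D+2)k}\pi+C2^{-k}.
\end{equation}

To treat both theorems at once, we use the following convention. If $(\mathbf C)$ holds, we set $\varrho(v,w)=\dgr(Y_v,Y_w)$. Otherwise we set $\varrho(v,w)=\|Y_v-Y_w\|_1$ and we replace $X(h)$ by $\|S_h-S_0\|_1$. In both cases the conclusion of Proposition \ref{moments} holds. If $w$ is an ancestor of $u$, then $\varrho(w,u)$ is at most the value $X[w,u]$ of $X$ on $[w,u]$.

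\begin{proposition}\label{cont}
Let $\varepsilon\in(0,1)$. For all large $n$ and all $k\le m$, with $\bP_n$-probability at least $1-C2^{-k}$,
\[
\varrho(v,w)\le C2^{\varepsilon k}r_k\qquad\text{for all }v,w\in\tau\text{ with }d_\tau(v,w)\le2h_k .
\]
\end{proposition}

\begin{proof}
Apply \eqref{union} at each scale $j\in[k,m]$, together with Proposition \ref{moments} for a large $p$. With probability at least $1-C2^{-k}$, the following holds for all these $j$: for every $h_j$-node $u$ and every ancestor $w$ with $|u|-|w|\in\{h_j,2h_j,\dots,8h_j\}$, we have $\varrho(w,u)\le2^{\varepsilon j}r_j$.

For $k<j\le m$, either $v_{j-1}=v_j$ or $(v_{j-1},v_j)$ is such a pair. Also $\varrho(v_m,v)\le1=r_m$. Summing over $j$ gives $\varrho(v_k,v)\le C2^{\varepsilon k}r_k$ for every $v$.

Now let $z$ be an ancestor of $v$ with $|v|-|z|\le2h_k$. Then $z_k$ is an ancestor of $v_k$ at distance $0$, $h_k$ or $2h_k$, so $\varrho(z,v)\le C2^{\varepsilon k}r_k$. We conclude by taking for $z$ the most recent common ancestor of $v$ and $w$.
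\end{proof}

Given $A\ge1$, we say that the index $j$ is \emph{good} for $v$ if
\[
\|Y_v-Y_{v_j}\|_1\le Ar_j\qquad\text{and}\qquad\theta_{v_j}\text{ covers }B(Y_{v_j},r_j/A).
\]
It is \emph{very good} if in addition $\varrho(v,v_j)\le Ar_j$. Let $\mathcal G_{n,k}$ be the event that every $v$ with $|v|\ge h_k$ has at least $k/2$ very good indices in $[k,2k)$.

\begin{proposition}\label{john}
There is $A$ such that $\limsup_n\bP_n(\mathcal G_{n,k}^c)\le C2^{-k}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
We may assume that $k$ is large. Let $|v|\ge h_k$. The vertex $u=v_{3k}$ is an $h_{3k}$-node, and $|u|$ determines the generations of $v_k,\dots,v_{3k}$. For $k\le j<3k$, the length of $[v_j,v_{j+1}]$ lies in $(h_j/2,2h_j)$.

Given $A_0\ge1$, let $\omega_j$ be the least integer $i\ge0$ such that $X[v_j,v_{j+1}]\le A_02^ir_j$. We increase $\omega_j$ by $1$ if $[v_j,v_{j+1}]$ does not cover $B(Y_{v_j},r_j/A_0)$. When $[\varnothing,u]$ is a backbone, the $\omega_j$ are independent.

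Fix $Q$ so large that $4^{3(D+2)}\cdot4\,Q^{-1/4}\le1/2$. We use Proposition \ref{moments} with $2^p>Q$, and Lemma \ref{exponent} with any admissible $\alpha$. They allow us to choose $A_0$, independently of $k$, such that $\bE[Q^{\omega_j}]\le2$ for all $j\in[k,3k)$ when $n$ is large. Then
\[
\bP\Big(\sum_{k\le j<3k}\omega_j\ge k/4\Big)\le4^kQ^{-k/4}.
\]
Apply \eqref{union} at scale $3k$, and Proposition \ref{cont} at scale $3k$ with $\varepsilon=1/4$. With probability at least $1-C2^{-k}$, every $v$ with $|v|\ge h_k$ satisfies
\[
\sum_{k\le j<3k}\omega_j<k/4\qquad\text{and}\qquad\varrho(v_{3k},v)\le C2^{3k/4}r_{3k}\le r_{2k}.
\]

Fix such a $v$. Say that $l\in[k,3k)$ \emph{spoils} $j$ if $0\le l-j<2\omega_l$. Fewer than $k/2$ indices are spoiled. If $j\in[k,2k)$ is not spoiled, then $\omega_l\le(l-j)/2$ for all $l\ge j$, and in particular $\omega_j=0$. Hence $\theta_{v_j}$ covers $B(Y_{v_j},r_j/A_0)$, and
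\[
\varrho(v_j,v)\le\sum_{l\ge j}A_02^{(l-j)/2}r_l+r_{2k}\le5A_0r_j .
\]
We take $A=5A_0$.
\end{proof}

\emph{From now on $A$ is the constant of Proposition \ref{john}.} The next lemma says that each node has its own chance of covering a neighbourhood of its position.

\begin{lemma}\label{trials}
Let $A'\ge1$. There are $c,C$ such that the following holds for each $j$ and all $n$ large in terms of $j$. For all $V\subset\bbR^d$ and $N\ge1$,
\[
\bP_n\Big(\begin{array}{c}\text{at least $N$ of the $h_j$-nodes $u$ satisfy $Y_u\in V$,}\\ \text{and for none of them is $B(Y_u,A'r_j)$ covered}\end{array}\Big)\le C4^{Dj}e^{-cN}.
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is an integer. Write $h=h_j$. Let $\cA$ be the event that at least $N$ nodes are located in $V$ and that, for each $u$ among the first $N-1$ of them in breadth-first order, the $h$-block of $u$ fails to cover $B(Y_u,A'r_j)$. This event contains the one in the statement.

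Explore the blocks in order. For each vertex, reveal first whether it is a node and then its block. The event $\cA$ requires the root to be a node, so Lemma \ref{single} gives $\bP(\cA)\le q(h)(1-c)^{N-1}$.

Let $u^*$ be the last node of $\tau$ in breadth-first order. Condition on $u^*$ and on the BRW without the strict descendants of $u^*$. This information determines $\cA$, and $\theta_{u^*}$ then has law $\bP(\,\cdot\mid h\le\Gamma<2h)$. By \eqref{smooth},
\[
\bP(\cA,\ \#\tau=n)\le\bP(\cA)\,\frac{C4^{Dj}p_n}{q(h)-q(2h)} .
\]
By (F1), $q(h)-q(2h)\ge cq(h)$ for large $h$, which gives the result.
\end{proof}

\subsection{Porous sets and proof of Theorem \ref{main1}.}
The following is an elementary form of the fact that mean porous sets are small; compare \cite{KR}.

\begin{lemma}\label{porous}
Let $A'\ge1$, $2k\le m$ and $\cZ\subset\bbZ^d$. Suppose that for each $z\in\cZ$, at least $k/2$ indices $j\in[k,2k)$ have the following property: some $y\in\bbZ^d\cap B(z,A'r_j)$ satisfies $B(y,r_j/A')\cap\cZ=\emptyset$. Then
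\[
\#(\cZ\cap B(0,R))\le CR^d/k\qquad\text{for all }R\ge r_k,
\]
where $C$ depends only on $A'$ and $d$.
\end{lemma}

\begin{proof}
We may assume that $\cZ\subset B(0,R)$. Let $\cZ_j$ be the set of $z\in\cZ$ for which $j$ has the stated property, and let
\[
O_j=\{y\in\bbZ^d:\ r_j/(2A')<\mathrm{dist}(y,\cZ)\le2A'r_j\}.
\]
If $z\in\cZ_j$, then $B(z,2A'r_j)$ contains at least $(r_j/(2A'))^d$ points of $O_j$. Double counting gives $\#\cZ_j\le C\#O_j$. The sets $O_j$ lie in $B(0,3A'R)$, and no point belongs to more than $C$ of them. Therefore $\frac k2\#\cZ\le\sum_j\#\cZ_j\le CR^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Skorokhod's representation theorem we may assume that \eqref{snake} holds almost surely. Then $\cR_n/\sqrt{a_n}\to K$ for the Hausdorff distance. So every limit point of the rescaled counting measures is dominated by $\Leb(\,\cdot\cap K)$, and it is enough to bound their total mass from below.

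Let $K_n$ be the set of lattice points within distance $1$ of $\sqrt{a_n}K$. Then $\#K_n\ge a_n^{d/2}\Leb(K)$. Fix $k$. For large $n$, each $z\in K_n$ is within distance $r_{3k}$ of some $Y_v$. If $|v|<h_k$, then $\|z\|_\infty\le(\eta_k+o(1))\sqrt{a_n}$, where
\[
\eta_k=2^{-3k}+\sup\{\|W_s\|:H_s\le4^{-k}\}\xrightarrow[k\to\infty]{}0 .
\]
Let $\cZ$ be the set of the remaining points of $K_n\setminus\cR_n$. On $\mathcal G_{n,k}$, this set satisfies the assumption of Lemma \ref{porous} with $A'=A+1$ and $y=Y_{v_j}$. Hence, on $\mathcal G_{n,k}$,
\[
a_n^{-d/2}\#\cR_n\ge\Leb(K)-(2\eta_k)^d-\frac Ck\Big(1+\sup_s\|W_s\|\Big)^d-o(1).
\]
We let $n\to\infty$ and then $k\to\infty$, using Proposition \ref{john}. This gives the convergence in probability.

On $\mathcal G_{n,k}\cap\{\Gamma\ge h_k\}$, a box of radius $r_{2k}/A$ is covered. Since $\max H>0$, it follows that $K$ contains a box almost surely.
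\end{proof}

\subsection{Parts of the range that touch must overlap.}
Fix $\ell\ge0$ and $k>\ell$. For an $h_\ell$-node $u$, let $\cC(u)=\{v\in\tau:v_\ell=u\}$. Its elements are descendants of $u$ at distance less than $2h_\ell$.

A pair $(u,u')$ of $h_\ell$-nodes with $|u|\ge|u'|$ and $d_\tau(u,u')>2h_\ell$ is called \emph{$k$-pinched} if the three conditions below hold.
\begin{itemize}
\item[(1)] Every $v\in\cC(u)$ has at least $k/2$ good indices in $[k,2k)$.
\item[(2)] There are $v\in\cC(u)$ and $w\in\cC(u')$ with $\|Y_v-Y_w\|_\infty\le r_{3k}$.
\item[(3)] For all $v\in\cC(u)$, all $j\in[k,2k)$ that are good for $v$, and all $w\in\cC(u')$, we have $Y_w\notin B(Y_{v_j},r_j/A)$.
\end{itemize}

\begin{proposition}\label{pinch}
For every $\ell$, $\ \lim_{k\to\infty}\limsup_{n\to\infty}\bP_n(\text{some pair of $h_\ell$-nodes is $k$-pinched})=0$.
\end{proposition}

\begin{proof}
By \eqref{mto} and (F3), the number of $h_\ell$-nodes is tight. It therefore suffices to bound, uniformly, the conditional probability given $\tau$ that a given pair is $k$-pinched.

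Write $h=h_\ell$. Let $u^-$ be the ancestor of $u$ at distance $h$, and let $z=Y_u-Y_{u^-}$. Condition on $\tau$ and on all steps except the $h$ steps between $u^-$ and $u$. Then $z$ has the law of simple random walk at time $h$.

The positions of the vertices of $\cC(u')$ do not depend on these $h$ steps. Otherwise some $w\in\cC(u')$ would be a strict descendant of $u^-$, so one of $u',u^-$ would be an ancestor of the other. We would also have $|u^-|<|w|<|u'|+2h$ and $|u'|\le|u^-|+h$. As both generations are multiples of $h$, this would give $d_\tau(u^-,u')\le h$, contradicting $d_\tau(u,u')>2h$.

Changing $z$ translates the positions of $\theta_u$. For $v\in\cC(u)$ and $j>\ell$, the vertex $v_j$ belongs to $\theta_u$, so whether $j$ is good for $v$ does not depend on $z$. Hence (1) is determined by the conditioning, and we may assume that it holds. Conditions (2) and (3) mean that $z$ belongs to a set $\cZ$ determined by the conditioning.

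Let $z\in\cZ$, take $v,w$ as in (2) for this value of $z$, and let $j\in[k,2k)$ be good for $v$. Set $y=z+Y_v-Y_{v_j}$, which lies in $B(z,Ar_j)$. If we replace $z$ by any $z'\in B(y,r_j/(2A))$, the new position of $v_j$ is within distance $r_j/(2A)+r_{3k}$ of $Y_w$. When $2^k\ge2A$ this distance is at most $r_j/A$, so (3) fails and $z'\notin\cZ$.

Thus Lemma \ref{porous} applies with $A'=2A$. Since $\sup_x\bP(z=x)\le Cr_\ell^{-d}$, we get for every $R\ge1$
\[
\bP(z\in\cZ)\le CR^d/k+\bP(\|z\|>Rr_\ell)\le CR^d/k+R^{-2}.
\]
We let $k\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Scaling limit of the graph metric.}\label{seclim}

We now assume $(\mathbf C)$.

\subsection{Subsequential limits.}
Let $F_n$ be the set of points of $\bbZ^d$ that are incident to a lattice edge not in $\cR_n$. Set
\[
\varphi_n(x)=\mathrm{dist}\big(x,F_n/\sqrt{a_n}\big),\qquad x\in\bbR^d.
\]
These functions are $1$-Lipschitz, and they are tight for the uniform topology by \eqref{snake}. The pseudo-metrics $\Delta_n$ of \eqref{cvdist} are tight, with continuous limit points, by Proposition \ref{cont} and \eqref{snake}. (One may interpolate $\Delta_n$ continuously at the cost of an error $O(a_n^{-1/2})$.)

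Take any subsequence along which $(\Delta_n,\varphi_n)$ converges in law, jointly with \eqref{snake}, to some $(\Delta,\varphi)$. By Skorokhod's theorem, we realise the corresponding BRWs on one probability space so that all these convergences are almost sure and uniform. We have to prove that $\Delta(s,t)=d_K(W_s,W_t)$.

We use the following remark several times. By Fatou's lemma, events $E_{n,k}$ satisfy
\[
\bP(E_{n,k}\text{ occurs for infinitely many }n)\ge1-\limsup_n\bP(E_{n,k}^c).
\]
If $\sum_k\limsup_n\bP(E_{n,k}^c)<\infty$, the Borel--Cantelli lemma then shows that almost surely, for all large $k$, the event $E_{n,k}$ occurs for infinitely many $n$. We say in this case that the events \emph{persist}. The events $\mathcal G_{n,k}$ and those of Proposition \ref{cont} persist. In particular, almost surely, for every $\beta<1/2$ there is $C_\beta<\infty$ such that
\begin{equation}\label{holder}
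\|W_s-W_t\|_1\le\Delta(s,t)\le C_\beta\,d_H(s,t)^\beta\qquad\text{for all }s,t .
\end{equation}

\begin{lemma}\label{limit}
Almost surely, there is a continuous metric $\delta$ on $K$ such that $\Delta(s,t)=\delta(W_s,W_t)$. It has the following properties.
\begin{itemize}
\item[(a)] $d_K\le\delta$.
\item[(b)] If $\varphi(x)>0$, then $B(x,\varphi(x)/2)\subset K$, and $\delta$ coincides with the $\ell^1$-distance on this box.
\item[(c)] Let $K^{(j)}=K\cap\frac{2^{-j}}{4A}\bbZ^d$. For every $x\in K\setminus\{0\}$ and all large $k$, there are at least $k/2$ indices $j\in[k,2k)$ such that $\delta(x,K^{(j)})\le(A+d)2^{-j}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $W_s=W_t$ implies $\Delta(s,t)=0$. Fix $\ell$. By Propositions \ref{john} and \ref{pinch}, there are a.s.~infinitely many $k$ such that, for infinitely many $n$, the event $\mathcal G_{n,k}$ occurs and no pair of $h_\ell$-nodes is $k$-pinched.

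Suppose that $W_s=W_t$. Take such $k$ and $n$, and let $v,w$ be the vertices visited at times $\lfloor2ns\rfloor$ and $\lfloor2nt\rfloor$. If $n$ is large, then $\|Y_v-Y_w\|_\infty\le r_{3k}$. We may assume that $|v_\ell|\ge|w_\ell|$.

If $d_\tau(v_\ell,w_\ell)\le2h_\ell$, then $d_\tau(v,w)\le6h_\ell$. Otherwise the pair $(v_\ell,w_\ell)$ satisfies (1) and (2), so it violates (3). There are then vertices $v',w'$ with $d_\tau(v,v')\le4h_\ell$ and $d_\tau(w,w')\le4h_\ell$ such that $Y_{w'}$ lies in a covered box with centre $Y_{v'}$ and radius at most $r_k$. Hence $\dgr(Y_{v'},Y_{w'})\le dr_k$.

In both cases, letting $n\to\infty$ and using \eqref{holder}, we obtain
\[
\Delta(s,t)\le2C_{1/4}\,(6\cdot4^{-\ell})^{1/4}+d\,2^{-k}.
\]
Letting $k\to\infty$ and then $\ell\to\infty$ gives $\Delta(s,t)=0$.

So $\Delta$ induces a metric $\delta$ on $K$. It is continuous because $W:[0,1]\to K$ is a quotient map. By compactness of $[0,1]$, whenever $x_n,y_n\in\cR_n$ satisfy $x_n/\sqrt{a_n}\to x$ and $y_n/\sqrt{a_n}\to y$, we have
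\begin{equation}\label{pointwise}
\dgr(x_n,y_n)/\sqrt{a_n}\longrightarrow\delta(x,y).
\end{equation}

(a) Rescale a geodesic of $\cR_n$ from $x_n$ to $y_n$, and parametrise it by $\ell^1$-length. By the Arzel\`a--Ascoli theorem, a subsequence converges to a path in $K$ from $x$ to $y$. Its $\ell^1$-length is at most $\delta(x,y)$.

(b) For large $n$, the box $\sqrt{a_n}\,B(x,3\varphi(x)/4)$ is covered. We conclude by \eqref{pointwise}.

(c) Write $x=W_s$. Since $x\neq0$, we have $H_s>0$. Take $k$ so large that $H_s>4^{-k}$ and that $\mathcal G_{n,k}$ occurs for infinitely many $n$. Along a further subsequence, the vertex $v=v(\lfloor2ns\rfloor)$ has a fixed set of at least $k/2$ very good indices $j$, and each $Y_{v_j}/\sqrt{a_n}$ converges to some $y_j$. Then $\delta(x,y_j)\le A2^{-j}$ and $\varphi(y_j)\ge2^{-j-1}/A$. By (b), the point of $\frac{2^{-j}}{4A}\bbZ^d$ nearest to $y_j$ belongs to $K$ and is within $\delta$-distance $d2^{-j}$ of $y_j$.
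\end{proof}

\subsection{Rectifiable paths in the limit set.}
A rectifiable path is nearly straight on small scales, so it has few possible discretisations. On the other hand, each node near the path has a chance to cover a piece of it. We compare these two effects.

\begin{proposition}\label{null}
Almost surely, for every Lipschitz path $\zeta:[0,T]\to K$ with $\|\zeta'\|=1$ a.e., the set $E=\{t:\varphi(\zeta(t))=0\}$ has Lebesgue measure zero.
\end{proposition}

\begin{proof}
\emph{Step 1: a small family of tubes.} Let $\varepsilon\in(0,1/12)$ be a constant to be chosen below. Fix $e\in\mathbb Q^d$ and $\lambda\in\{2^{-i}:i\in\bbN\}$. For large $j$, put $\rho=2^{-j}$ and $N=\lambda/\rho$. Let $\cV_j$ be the family of sets
\[
V=\bigcup_{i\in J}B\big(z_i+i\rho e,\ (A+4)\rho\big),
\]
where $J$ and $(z_i)$ satisfy the following conditions:
\begin{itemize}
\item $J\subset\{1,\dots,N\}$ and $\#J\ge(1-\varepsilon)N$;
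\item $z_1,\dots,z_N\in\rho\bbZ^d$, with $\|z_1\|_\infty\le j$ and $\|z_{i+1}-z_i\|_\infty\le5\rho$;
\item $z_{i+1}\neq z_i$ for at most $\varepsilon N$ indices $i$.
\end{itemize}
For large $j$,
\[
\#\cV_j\le(3j2^j)^d\;11^{d\varepsilon N}\Big(\sum_{i\le\varepsilon N}\binom Ni\Big)^2\le e^{\eta(\varepsilon)N},
\]
where $\eta(\varepsilon)$ depends only on $\varepsilon$ and $d$, and tends to $0$ with $\varepsilon$.

Set $A'=2A+18$ and $c_1=1/(8\sqrt d\,(A+1))$. Call $V\in\cV_j$ \emph{defective} if at least $c_1N$ of the $h_j$-nodes $u$ satisfy $Y_u\in\sqrt{a_n}V$, and $B(Y_u,A'r_j)$ is covered for none of them. Let $c$ be the constant of Lemma \ref{trials}, and fix $\varepsilon$ so that $\eta(\varepsilon)\le cc_1/2$. This choice does not depend on $e$ or $\lambda$. For large $j$,
\[
\limsup_n\bP(\text{some }V\in\cV_j\text{ is defective})\le C4^{Dj}\exp(-cc_1\lambda2^j/2).
\]
Hence, for each of the countably many pairs $(e,\lambda)$, the following events persist:
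\[
E_{n,k}=\mathcal G_{n,k}\cap\{\text{no }V\in\cV_j\text{ with }k\le j<2k\text{ is defective}\}.
\]
The rest of the argument is deterministic.

\smallskip
\emph{Step 2: a nearly straight piece of the path.} Suppose that $E$ has positive measure. Since $\|\zeta'\|=1$ a.e., the set $\zeta^{-1}(0)$ is null. So there is $t_0\in E$, with $\zeta(t_0)\neq0$, which is a Lebesgue point of both $\mathbf 1_E$ and $\zeta'$. We can then find $(e,\lambda)$ such that $I=[t_0,t_0+\lambda]$ satisfies
\[
0\notin\zeta(I),\qquad\Leb(I\setminus E)\le\varepsilon\lambda,\qquad\int_I\|\zeta'(t)-e\|\,dt\le\varepsilon\lambda .
\]
In particular $|\,\|e\|-1|\le\varepsilon$. By compactness, $H$ is bounded away from $0$ on $W^{-1}(\zeta(I))$.

Take $k$ large, and then $n$ large such that $E_{n,k}$ occurs and $\|\varphi_n-\varphi\|_\infty\le2^{-2k}$. To each $t\in I$ we can assign, measurably, a vertex $v^t$ with
\[
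|v^t|\ge h_k\qquad\text{and}\qquad\|Y_{v^t}/\sqrt{a_n}-\zeta(t)\|_\infty\le2^{-2k}.
\]
Each $v^t$ has at least $k/2$ good indices in $[k,2k)$. By averaging, some $j\in[k,2k)$ is good for $v^t$ for a set of times $t$ of measure at least $\lambda/2$. We fix this $j$ and construct a defective element of $\cV_j$. This will contradict $E_{n,k}$.

\smallskip
\emph{Step 3: construction of the tube.} For $1\le i\le N$ let
\[
I_i=[t_0+(i-1)\rho,\,t_0+i\rho],\qquad g_i=\zeta(t_0+i\rho)-i\rho e .
\]
Let $J$ be the set of $i$ such that $I_i$ meets $E$. Then $\#J\ge(1-\varepsilon)N$. We have $\|g_{i+1}-g_i\|\le3\rho$ and $\sum_i\|g_{i+1}-g_i\|\le\varepsilon N\rho$.

Put $i_1=1$, and let $i_{s+1}$ be the first $i>i_s$ with $\|g_i-g_{i_s}\|>\rho$. There are at most $\varepsilon N$ such indices after $i_1$. For $i_s\le i<i_{s+1}$, let $z_i$ be a point of $\rho\bbZ^d$ nearest to $g_{i_s}$, the same for all these $i$. Since $K$ is bounded and $k$ is large, these data define a set $V\in\cV_j$. Moreover $\|z_i-g_i\|_\infty\le2\rho$, so that
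\begin{equation}\label{tube}
\zeta(I_i)\subset B(z_i+i\rho e,\,3\rho).
\end{equation}

\emph{Step 4: the tube is defective.} By \eqref{tube}, every point of $V$ is within distance $(A+7)\rho$ of $\zeta(E)$. Hence $\varphi_n\le(A+8)\rho$ on $V$. If $B(Y_u,A'r_j)$ is covered, then
\[
\varphi_n(Y_u/\sqrt{a_n})\ge(A'r_j-1)/\sqrt{a_n}>(A+8)\rho .
\]
So this box is covered for no node $u$ located in $\sqrt{a_n}V$.

It remains to count these nodes. Let $I^*$ be the set of $t\in\bigcup_{i\in J}I_i$ such that $j$ is good for $v^t$. Its measure is at least $(\frac12-\varepsilon)\lambda$. For $t\in I^*$, the rescaled position of the $h_j$-node $(v^t)_j$ is within distance $(A+1)\rho$ of $\zeta(t)$. By \eqref{tube} it lies in $V$.

The function $\mathsf p(t)=\langle\zeta(t),e\rangle/\|e\|$ is $1$-Lipschitz and increases by at least $(1-2\varepsilon)\lambda$ over $I$. Therefore
\[
\Leb(\mathsf p(I^*))\ge(1-2\varepsilon)\lambda-(\tfrac12+\varepsilon)\lambda\ge\lambda/4 .
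\]
A single node accounts for a part of $\mathsf p(I^*)$ of length at most $2\sqrt d\,(A+1)\rho$. So at least $c_1N$ distinct nodes are located in $\sqrt{a_n}V$, and $V$ is defective.
\end{proof}

\subsection{Proof of Theorem \ref{main2}.}

\paragraph{Identification of the limit.}
By Lemma \ref{limit}\,(a), it remains to prove that $\delta\le d_K$. Let $\zeta:[0,T]\to K$ be a rectifiable path, parametrised by Euclidean arc length. Define the continuous function
\[
\Phi(t)=\delta(\zeta(0),\zeta(t)).
\]
The set $E=\{t:\varphi(\zeta(t))=0\}$ is compact, and it is null by Proposition \ref{null}. On its complement, Lemma \ref{limit}\,(b) shows that $\Phi$ is locally Lipschitz with $|\Phi'|\le\|\zeta'\|_1$ a.e. Therefore
\begin{equation}\label{off}
\Leb\big(\Phi([0,T]\setminus E)\big)\le\int_0^T\|\zeta'(t)\|_1\,dt .
\end{equation}

We claim that $\Phi(E)$ is null. Put $A_1=A+d$. Let $K^{(j)}_E$ be the set of points of $K^{(j)}$ within distance $A_12^{-j}$ of $\zeta(E)$. Since $E$ is compact and null, it meets $o(2^j)$ dyadic intervals of length $2^{-j}$. The grid that defines $K^{(j)}$ has mesh $2^{-j}/(4A)$, so each such interval accounts for a bounded number of points of $K^{(j)}_E$. Thus $\#K^{(j)}_E=o(2^j)$. It follows that the sets
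\[
U_j=\bigcup_{y\in K^{(j)}_E}\big[\delta(\zeta(0),y)-A_12^{-j},\ \delta(\zeta(0),y)+A_12^{-j}\big]
\]
satisfy $\Leb(U_j)\to0$.

Let $t\in E$ with $\zeta(t)\neq0$. By Lemma \ref{limit}\,(c), and because $\delta$ dominates the $\ell^1$-distance,
\[
\liminf_{k\to\infty}\frac1k\sum_{k\le j<2k}\mathbf 1_{U_j}(\Phi(t))\ge\frac12 .
\]
The times with $\zeta(t)=0$ give at most one value of $\Phi$. By Fatou's lemma,
\[
\Leb(\Phi(E))\le2\liminf_{k\to\infty}\frac1k\sum_{k\le j<2k}\Leb(U_j)=0 ,
\]
which proves the claim.

Since $\Phi$ is continuous, its image contains $[0,\Phi(T)]$. The claim and \eqref{off} then give $\delta(\zeta(0),\zeta(T))\le\int_0^T\|\zeta'\|_1$. Hence $\delta=d_K$.

The quantity $d_K(W_s,W_t)$ is a measurable function of $W$, since it is lower semicontinuous by the Arzel\`a--Ascoli theorem. All subsequential limits therefore have the same law, and \eqref{cvdist} follows.

\paragraph{Proof of $(i)$.}
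Finiteness, continuity and the H\"older bound follow from $d_K=\delta$, Lemma \ref{limit} and \eqref{holder}. In particular $d_K$ induces the Euclidean topology on $K$. The infimum that defines $d_K$ is attained, again by the Arzel\`a--Ascoli theorem, so $(K,d_K)$ is a compact geodesic space.

Its Hausdorff dimension is at least $d$, because $K$ contains a box and $d_K$ dominates the $\ell^1$-distance. By Lemma \ref{limit}\,(c), for every $j_0$ the set $K\setminus\{0\}$ is covered by the $d_K$-balls of radius $A_12^{-j}$ centred on $K^{(j)}$, $j\ge j_0$. Since $\#K^{(j)}=O(2^{jd})$, the dimension is at most $d$.

\paragraph{End of the proof of $(ii)$.}
Realise \eqref{snake}, \eqref{cvdist} and the convergence of Theorem \ref{main1} almost surely. For $x\in\cR_n$, let $s$ be the first time such that $Y_{v(\lfloor2ns\rfloor)}=x$, and set $\chi_n(x)=W_s$. Then $\chi_n(0)=0$ and
\[
\sup_{x\in\cR_n}\|\chi_n(x)-x/\sqrt{a_n}\|\to0,\qquad
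\sup_{x,y\in\cR_n}\big|d_K(\chi_n(x),\chi_n(y))-\dgr(x,y)/\sqrt{a_n}\big|\to0 .
\]
Since $d_K$ is continuous, $\chi_n(\cR_n)$ becomes dense in $(K,d_K)$.

By Theorem \ref{main1}, the image of $a_n^{-d/2}\mathbf m_{\mathtt{count}}$ under $\chi_n$ converges weakly to Lebesgue measure on $K$. The contour crosses each edge of $\tau$ twice, so \eqref{snake} shows that the image of $\frac1n\mathbf m_{\mathtt{occ}}$ converges weakly to $\mu_W$. Weak convergence is the same for $d_K$ and for the Euclidean distance. These properties of the maps $\chi_n$ give both Gromov--Hausdorff--Prokhorov limits.

Finally, the distance in the induced subgraph is at most $\dgr$. The argument of Lemma \ref{limit}\,(a) applies to it and gives the lower bound $d_K$ along any convergent sequence of pairs of points. By compactness, the two distances differ by $o(\sqrt{a_n})$ uniformly. This completes the proof of Theorem \ref{main2}. \hfill$\blacksquare$

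\end{document}
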